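\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{assumption}[equation]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sym}{\mathrm{Sym}_0}
\newcommand{\cM}{\mathcal M}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[Failure of maximal regularity for Stokes systems]
{Failure of maximal regularity for generalized Stokes systems with Uhlenbeck structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

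\begin{abstract}
We prove that weak solutions of the generalized Stokes system
\[
\div\Big(\frac{\phi'(|Eu|)}{|Eu|}Eu\Big)=DP,\qquad \div u=0,
\]
where $Eu$ is the symmetric gradient, need not be of class $C^1$. For every $n\ge4$ and $1<p<\infty$ we construct a function $\phi$, smooth on $(0,\infty)$ with $\phi''(t)\approx t^{p-2}$, and a Lipschitz solution with discontinuous strain rate and unbounded pressure. Thus Uhlenbeck's theorem does not carry over to generalized Newtonian fluids.

In dimension three we obtain the same conclusion after replacing $|Eu|$ by a rotation invariant norm of $Eu$ which is arbitrarily close to the Euclidean one. We also construct minimizers with unbounded gradient for Hencky-type energies. In particular, a smooth uniformly convex functional on maps from $\R^3$ to $\R^3$ can have a non-Lipschitz minimizer.
\end{abstract}

\maketitle

\section{Introduction}

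This paper concerns the interior regularity of vector fields $u:\Omega\subset\R^n\to\R^n$ which solve
\begin{equation}\label{stokes}\tag{$\div F$}
\div D_\xi F(Eu)=DP,\qquad \div u=0,
\end{equation}
or the compressible counterpart
\begin{equation}\label{hencky}\tag{$\min F$}
\min_u\int_\Omega F(E^Du)+\tfrac12(\div u)^2\,dx .
\end{equation}
Here $Eu:=\frac12(Du+Du^T)$, $E^Du$ is its trace-free part, and $F$ is a convex function on the space $\Sym$ of trace-free symmetric matrices. The first problem describes slow steady flows of generalized Newtonian fluids \cite{Lad67}. The second one is Hencky's model in the deformation theory of plasticity. We refer to \cite{FS00} for both.

For scalar problems, the maximal regularity is well understood. Solutions are of class $C^{1,\alpha}$ under power growth \cite{Ura68} and Orlicz growth \cite{Lie91}. H\"ast\"o and Ok proved this for non-autonomous energies $\phi(x,|Du|)$ in \cite{HO22a}. In \cite{HO22b} they showed that the dependence on the modulus of the gradient, the so-called \emph{Uhlenbeck structure}, can be replaced by quasi-isotropic ellipticity.

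For systems, ellipticity alone does not suffice. Ne\v cas \cite{Nec77} found a singular minimizer of a smooth uniformly convex functional in high dimension. \v Sver\'ak and Yan \cite{SY00,SY02} found non-Lipschitz ones from $\R^3$ to $\R^5$ and from $\R^4$ to $\R^3$, and Mooney and Savin \cite{MS16} a Lipschitz singular one from $\R^3$ to $\R^2$. On the other hand, minimizers of $\int\phi(|Du|)\,dx$ are $C^{1,\alpha}$ in all dimensions. This is Uhlenbeck's theorem \cite{Uhl77}, extended to Orlicz growth by Diening, Stroffolini and Verde \cite{DSV09}.

It is a long-standing question whether Uhlenbeck structure has the same effect for the symmetric gradient, that is, whether solutions of \eqref{stokes} with $F(\xi)=\phi(|\xi|)$ are $C^{1,\alpha}$. The answer is positive in the plane \cite{DKS14,KMS99}. In higher dimensions the known results give partial regularity, second derivatives and a limited gain of integrability, see, e.g., \cite{BF11,DK13,FS00}. The question also matters for non-autonomous problems. Electrorheological fluids \cite{Ruz00} are a main motivation for non-standard growth, but for $n\ge3$ only partial $C^{1,\alpha}$-regularity is known for them \cite{AM02}. A comparison argument like that of \cite{HO22b} would require everywhere regularity of the autonomous problem. We show that the answer is negative for every $n\ge4$, and that for $n=3$ regularity fails arbitrarily close to the Uhlenbeck class.

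\medskip

Our integrands have the form $F(\xi)=\phi(\|\xi\|)$, with $\phi$ and $\|\cdot\|$ as follows.

\begin{assumption}\label{ass:phi}
Let $1<p<\infty$. The function $\phi\in C^1([0,\infty))\cap C^\infty((0,\infty))$ satisfies:
\begin{enumerate}
\item $\phi(0)=0$ and $\phi''>0$ in $(0,\infty)$;
\item $\phi'(t)=t^{p-1}$ outside a compact subset of $(0,\infty)$.
\end{enumerate}
\end{assumption}

\begin{assumption}\label{ass:norm}
One of the following holds:
\begin{enumerate}
\item $n\ge4$, $\kappa=0$ and $\|\xi\|=|\xi|$ is the Euclidean norm;
\item $n=3$, $0<\kappa\le\kappa_0$ and
\[
\|\xi\|^2=\Big(1-\frac\kappa9\Big)|\xi|^2+6\kappa\frac{(\det\xi)^2}{|\xi|^4}.
\]
\end{enumerate}
\end{assumption}

Here $\kappa_0\in(0,1)$ is an absolute constant such that $H(\xi):=\frac12\|\xi\|^2$ satisfies $\frac12\le D^2_\xi H\le2$ in $\Sym\setminus\{0\}$. Thus $\|\cdot\|$ is a norm which is invariant under rotations of $\R^n$. With $t=\|\xi\|$, the Hessian of $F$ lies between $\min\{\phi''(t),\phi'(t)/t\}D^2_\xi H$ and $\max\{\phi''(t),\phi'(t)/t\}D^2_\xi H$. Hence $F$ has standard growth and ellipticity:
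\[
D^2_\xi F(\xi)\tilde\xi:\tilde\xi\approx|\xi|^{p-2}|\tilde\xi|^2\quad\text{for all }\xi,\tilde\xi\in\Sym,\ \xi\ne0 .
\]
A \emph{weak solution} is a pair $(u,P)\in W^{1,p}_\loc\times L^1_\loc$ satisfying \eqref{stokes} in the sense of distributions.

\begin{theorem}[Singular solutions]\label{thm:PDE}
Let $1<p<\infty$ and let Assumption~\ref{ass:norm} hold. There exist $\phi$ satisfying Assumption~\ref{ass:phi} and a weak solution $(u,P)$ of \eqref{stokes} in $\R^n$ with $F(\xi)=\phi(\|\xi\|)$ such that
\begin{enumerate}
\item $u$ is Lipschitz continuous and positively homogeneous of degree one;
\item $Eu$ is discontinuous at the origin and $P$ is unbounded near the origin.
\end{enumerate}
If $n\in\{3,4\}$, then $u$ is smooth in $\R^n\setminus\{0\}$.
\end{theorem}

By strict convexity and Korn's inequality, $u$ is the only solution in the unit ball with its boundary values. So the singularity cannot be avoided by selecting another solution. In the compressible problem even Lipschitz continuity is lost.

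\begin{theorem}[Non-Lipschitz minimizers]\label{thm:functional}
Let $n\in\{3,4\}$ and let Assumption~\ref{ass:norm} hold. There exist $\phi$ satisfying Assumption~\ref{ass:phi} with $p=2$ and a local minimizer $u\in W^{1,2}_\loc(\R^n,\R^n)$ of \eqref{hencky} with $F(\xi)=\phi(\|\xi\|)$ such that $u$ is smooth in $\R^n\setminus\{0\}$ and
\[
|Du(x)|\approx\log\tfrac1{|x|}\quad\text{near the origin.}
\]
\end{theorem}

\begin{remark}
We do not settle the case $n=3$ with the Euclidean norm. It is exactly the borderline of our construction: the condition $\kappa>0$ is used only once, in Step~1 of the proof of Lemma~\ref{lem:linear}. Nor do we treat the pure power $\phi(t)=t^p$, or the functional $\int\phi(|Eu|)\,dx$ without a constraint.
\end{remark}

We next describe the proof and the plan of the paper. As in \cite{MS16,Nec77,SY00}, we first choose a homogeneous map and then fit an integrand to it. In those papers the integrand is a function of several variables, whereas we have only one variable at our disposal. Our starting point is that the pressure of a homogeneous flow may contain the term $c\log|x|$. In Section~\ref{sect:prelim} this leads to one ordinary differential equation for an axisymmetric flow and its viscosity. In Section~\ref{sect:phi} we obtain $\phi$, provided that strain rate and stress both increase from the north pole of the unit sphere to the south pole.

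The main difficulty is to achieve this monotonicity. In Section~\ref{sect:linear} we do so for the equation linearized at a uniaxial extension, at the price of a line force along the northern half-axis. In Section~\ref{sect:approx} we replace the line force by a thin cone of very low viscosity, in which the strain rate is still monotone. The theorems are proved in Section~\ref{sect:proofs}, and Section~\ref{sect:examples} contains some consequences.

\section{Preliminaries}\label{sect:prelim}

\subsection{Notation and definitions}
Until Section~\ref{sect:proofs} we assume that $n\in\{3,4\}$. When $n=4$, all terms with the factor $\kappa$ are omitted. We write $f\lesssim g$ if $f\le Lg$ for a constant $L$, and $f\approx g$ if $f\lesssim g\lesssim f$.

Let $r=|x|$, let $\theta\in[0,\pi]$ be the angle between $x$ and the positive $x_n$-axis, and let $e_r,e_\theta$ be the corresponding unit vectors. For functions of $\theta$, a prime denotes the derivative. We abbreviate
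\[
\ell:=n-2,\quad \beta:=\frac n{n-1},\quad S:=\sin\theta,\quad C:=\cos\theta,\quad k:=\cot\theta,\quad w:=S^\ell .
\]
\emph{Axisymmetric} means equivariant under all orthogonal maps which fix the $x_n$-axis pointwise. We identify functions of $\theta$ with axisymmetric $0$-homogeneous functions. Smoothness at a pole always refers to the sphere; for a function of $\theta$ it is equivalent to smoothness in the variable $\cos\theta$.

\subsection{Axisymmetric fields}
The field $u=r(a(\theta)e_r+b(\theta)e_\theta)$ is divergence-free if and only if
\begin{equation}\label{divfree}
na+b'+\ell kb=0 .
\end{equation}
In this case we call $u$ a \emph{flow}. A flow is determined by $b$. We set
\[
s:=\tfrac12a',\quad e:=a+kb,\quad q:=kb-b',\quad y:=s-b,\quad v:=2s-b-kq .
\]
In an orthonormal frame which starts with $e_r,e_\theta$ we have
\[
Eu=\begin{pmatrix}a&s\\ s&e-q\end{pmatrix}\oplus eI_\ell ,
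\]
and \eqref{divfree} gives $q=(n-1)e+a=ne-kb$. Together with $b=kq+v-2y$ this yields
\begin{equation}\label{inverse}
q=nS^2e-SC(v-2y),\quad b=nSCe+S^2(v-2y),\quad a=e-kb,\quad s=b+y .
\end{equation}
Differentiating, with $b'=kb-q$ and $k'=-1-k^2$, we find that
\begin{equation}\label{kinematic}
e'=v,\qquad q'=2s+(n-1)v,\qquad v'=2y'-nkv .
\end{equation}
Moreover $|Eu|^2=\beta a^2+\frac\ell{n-1}q^2+2s^2$, so that $\frac12(|Eu|^2)'=\ell qv+2sy'$.

Suppose that $n=3$. The eigenvalues of $\xi\in\Sym$ satisfy $\prod_{i<j}(\lambda_i-\lambda_j)^2=\frac12|\xi|^6-27(\det\xi)^2$. Let $\lambda_1,\lambda_2$ be the eigenvalues of the $2\times2$ block of $Eu$. Then $\|Eu\|^2=|Eu|^2-\kappa g\chi^2$, where
\[
g:=\frac{2(\lambda_1-\lambda_2)^2}{9|Eu|^4},\qquad
\chi:=(\lambda_1-e)(\lambda_2-e)=\tfrac12(q-3a)q-s^2 .
\]
Note that $g$ is a smooth function of $(a,q,s^2)$ where $Eu\neq0$, and that
\begin{equation}\label{chi}
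\chi=kbq-s^2=-y^2-bv,\qquad \chi'=-2sy'+(2kb+q)v .
\end{equation}
In both dimensions, $N:=\|Eu\|$ satisfies
\begin{equation}\label{Nprime}
NN'=\ell qv+2sy'-\tfrac\kappa2(g\chi^2)' .
\end{equation}

\subsection{The radial equation}
Let $\Sigma:=D_\xi H(Eu)\in\Sym$ and let $m=m(\theta)$ be a function, which plays the role of the viscosity. Since $\Sigma$ is trace-free, $x\cdot\div(m\Sigma)=\div(m\Sigma x)$, and this equals
\[
\cM m:=\frac1w(wm\Sigma_{r\theta})'+nm\Sigma_{rr}.
\]
We will solve
\begin{equation}\label{radial}
\cM m=c
\end{equation}
with a constant $c>0$. If $H(Eu)$ is regarded as a function of $(a,q,s)$, then $\Sigma_{r\theta}=\frac12H_s$ and $n\Sigma_{rr}=(n-1)H_a$. This function is even in $s$ and $H_{ss}\ge1$. Hence, for given $m>0$, equations \eqref{divfree} and \eqref{radial} form the first order system
\begin{equation}\label{system}
a'=2s,\qquad b'=-na-\ell kb,\qquad (wT)'=w\big(c-(n-1)mH_a\big)
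\end{equation}
for $(a,b,T)$, where $s$ is determined by $mH_s=2T$. The system is regular in $(0,\pi)$ as long as $Eu\ne0$.

For $n=3$ we have $\Sigma_{r\theta}=s(1+\kappa\chi g_1)$ and $3\Sigma_{rr}=3a+\kappa\chi g_2$ with the smooth functions $g_1:=g-\chi g_s/(4s)$ and $g_2:=3qg-\chi g_a$ of $(a,q,s)$. Dividing \eqref{radial} by $m$ and subtracting \eqref{divfree}, we obtain in both dimensions the equivalent form
\begin{equation}\label{yeq}
y'+\ell ky+\frac{m'}ms+\kappa Z=\frac cm,\qquad
Z:=(s\chi g_1)'+\Big(k+\frac{m'}m\Big)s\chi g_1+\chi g_2 .
\end{equation}

\section{Construction of the growth function}\label{sect:phi}

In this section we give a criterion for the viscosity to have the form $m=\phi'(N)/N$.

\begin{definition}
A pair $(N,m)$ of smooth positive functions of $\theta\in[0,\pi]$ is \emph{monotone} if $N'>0$ in $(0,\pi)$ and $mN=f(N)$ for some $f\in C^\infty([N(0),N(\pi)])$ with $f'>0$.
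\end{definition}

This is a local property. In $(0,\pi)$ it means that
\begin{equation}\label{mon}
N'>0\quad\text{and}\quad (mN)'>0 .
\end{equation}
At a pole it is sufficient that
\begin{equation}\label{strict}
N'/S>0\quad\text{and}\quad (mN)'/S>0
\end{equation}
hold up to and including the pole, since these quotients are the derivatives with respect to $-\cos\theta$.

\begin{proposition}\label{prop:phi}
Let $u\in C^\infty(\R^n\setminus\{0\},\R^n)$ be axisymmetric and let $E^Du$ be $0$-homogeneous. Suppose that $(\|E^Du\|,m)$ is monotone and that $\sigma:=mD_\xi H(E^Du)$ satisfies $x\cdot\div\sigma=c$ for a constant $c$. Then:
\begin{enumerate}
\item for every $p\in(1,\infty)$ there is $\phi$ satisfying Assumption~\ref{ass:phi} such that $\sigma=D_\xi F(E^Du)$;
\item there is a smooth function $P_0$ of $\theta$ such that $\div\sigma=D(c\log r+P_0)$ in the sense of distributions in $\R^n$.
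\end{enumerate}
\end{proposition}

\begin{proof}
Extend $f$ to a smooth function on $(0,\infty)$ with positive derivative which equals $t^{p-1}$ for small and for large $t$. Let $\phi$ be its primitive with $\phi(0)=0$. Since $D_\xi F(\xi)=\frac{\phi'(\|\xi\|)}{\|\xi\|}D_\xi H(\xi)$, we obtain (1).

By symmetry and homogeneity, $r\div\sigma=ce_r+\Theta(\theta)e_\theta$. The smooth tangent field $\Theta e_\theta$ is the gradient on the sphere of $P_0:=\int_0^\theta\Theta$. This proves (2) away from the origin. As $\sigma$ is bounded and $r^{n-1}\log r\to0$ when $r\to0$, a cut-off argument removes the origin.
\end{proof}

\section{Auxiliary linear results}\label{sect:linear}

\subsection{The linearized equation}
Let $u_0(x):=(-\frac{x_1}{n-1},\dots,-\frac{x_{n-1}}{n-1},x_n)$. For this flow $N^2=\beta$, $y=v=0$,
\[
e=e_0:=-\tfrac1{n-1},\qquad s=b=-\beta SC,\qquad q=-\beta S^2,
\]
and, if $n=3$, $\chi=0$ and $g=\frac29$. We define
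\[
G[y,v]:=-\ell S^2v-2SCy' .
\]

\begin{lemma}\label{lem:expansion}
Let $I\subset(0,\pi)$ be compact and $\varrho:=|y|+|v|+|y'|+|m'/m|$. If $\varrho$ and $|e-e_0|$ are small, then in $I$
\[
\frac{N'}N=G[y,v]+R_1,\qquad
\frac{m'}ms+\kappa Z=-\beta SC\Big(\frac{m'}m-\frac\kappa3G[y,v]\Big)+R_2,
\]
where $R_1,R_2$ are smooth functions of $(\theta,e,y,v,y',m'/m)$ and $|R_i|\lesssim(\varrho+|e-e_0|)\varrho$.
\end{lemma}

\begin{proof}
By \eqref{inverse}--\eqref{Nprime}, the left-hand sides are smooth functions of these variables which vanish when $\varrho=0$. So it suffices to compute their linear parts at $u_0$. The first one is read off from \eqref{Nprime}. For the second one, let $n=3$ and $s_0:=-\frac32SC$. By \eqref{chi}, the linear part of $\chi g$ is $\frac13SCv$. For $u_0$ we have $s'+ks+3q=3(q-a)=-3$. Using \eqref{kinematic}, we see that the linear part of $Z$ is
\[
\tfrac13s_0(SCv)'-SCv=\tfrac13s_0\big((SCv)'+2v\big)=\tfrac13s_0(2SCy'+S^2v)=-\tfrac13s_0G[y,v].\qedhere
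\]
\end{proof}

This leads to the linear system
\begin{equation}\label{linear}
y'+\ell ky-\beta SC\nu=1,\qquad v'=2y'-nkv,
\end{equation}
where $\nu$ corresponds to $\frac{m'}m-\frac\kappa3G[y,v]$. One solution with $\nu=0$ is the pair $(y_1,v_1)$ of the flow $u_1$ given by
\[
a_1:=\frac1n,\qquad b_1:=\frac1w\int_\theta^\pi w .
\]
This flow is smooth for $\theta\in(0,\pi]$. We have $y_1=-b_1$ and $v_1=-k-(1+(n-1)k^2)b_1$. Thus $G_1:=G[y_1,v_1]$ equals $S$ if $n=3$ and $2b_1$ if $n=4$. In particular,
\begin{equation}\label{G1}
G_1/S>0\ \text{ in }(0,\pi]\qquad\text{and}\qquad\lim_{\theta\to0}S^nv_1<0 .
\end{equation}

\subsection{A monotone solution with a line force}
The limit in \eqref{G1} is non-zero because $u_1$ has sources on the northern half-axis. The next lemma removes the sources while keeping the linearized form of \eqref{mon}. What remains is a weaker singularity, whose sign will be essential.

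\begin{lemma}\label{lem:linear}
There exist $\nu\in C_0^\infty((0,\pi))$ and a smooth solution $(y_*,v_*)$ of \eqref{linear} in $(0,\pi)$ such that, with $G_*:=G[y_*,v_*]$,
\begin{enumerate}
\item $G_*>0$ and $\nu+(1+\frac\kappa3)G_*>0$ in $(0,\pi)$;
\item $(y_*,v_*,\nu)=(y_1,v_1,0)$ in $[\frac\pi2,\pi)$;
\item as $\theta\to0$, $wy_*$ tends to a limit $\delta>0$, while $wv_*$ and $wG_*$ remain bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
We use $k\in\R$ as the independent variable and denote $\frac d{dk}=-S^2\frac d{d\theta}$ by a dot. Set
\[
j:=-S^2v,\qquad K:=2y-S^2v,\qquad X:=\ell j-k\dot j,\qquad Y:=2X+2\beta S^2\nu .
\]
Then $\dot K-kX=S^2(v'-2y'+nkv)$. When this vanishes, $X=S^2G[y,v]$ and $2y'=(1+k^2)(\dot j-kX)$. Hence \eqref{linear} is equivalent to
\begin{equation}\label{jK}
\dot K=kX,\qquad \dot j=2-\ell kK+k^3X+kY .
\end{equation}
Condition (1) becomes
\begin{equation}\label{XY}
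X>0\quad\text{and}\quad Y>\lambda_*X,
\end{equation}
where $\lambda_*:=2-2\beta(1+\frac\kappa3)$. Thus $\lambda_*=-\frac23$ if $n=4$, and $\lambda_*=-1-\kappa$ if $n=3$. We denote by $j_1,K_1,X_1$ and $Y_1=2X_1$ the functions corresponding to $(y_1,v_1,0)$. They satisfy \eqref{XY}.

\emph{Step 1.} We solve \eqref{jK} without the constant term $2$, with $Y=\lambda_2X$ for a constant $\lambda_2>\lambda_*$. For $n=4$ we take
\[
\lambda_2=-\tfrac12,\qquad j_2=1-\tfrac12k^2,\qquad K_2=k^2,\qquad X_2=2 .
\]
For $n=3$, since $\kappa>0$, we can choose $\alpha\in(\frac{2\pi}3,\pi)$ with $\lambda_2:=2\cos\alpha>\lambda_*$. Let $\omega:=\exp(i\alpha)$ and let $\rho:=(1+\omega k^2)^{1/2}$ be the principal root. We take
\[
j_2=\Im(\omega\rho),\qquad K_2=\Im\rho,\qquad X_2=\Im(\omega/\rho).
\]
The equations follow from $\dot\rho=\omega k/\rho$ and $\omega^2=\lambda_2\omega-1$. As $k$ runs from $0$ to $\infty$, the argument of $\rho$ increases from $0$ to $\frac\alpha2$, and $\alpha+\frac\alpha2>\pi$. Therefore, in both dimensions, $X_2>0$, $j_2(0)>0$, $K_2(0)=0$, and $j_2(k_2)<0<K_2(k_2)$ for some $k_2>1$.

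\emph{Step 2.} Fix $R>0$ such that $j_1+Rj_2<0<K_1+RK_2$ at $k_2$. For small $t>0$ choose a smooth non-decreasing function $\psi$ which vanishes near $(-\infty,0]$, equals $R$ in $[t,\infty)$ and satisfies $k\dot\psi\le t$. This is possible because $1/k$ is not integrable at $0$. Set $j:=j_1+\psi j_2$, and define $K$ and $Y$ by \eqref{jK}, with $K=K_1$ and $Y=Y_1$ for $k\le0$. Uniformly in $[0,k_2+1]$,
\begin{gather*}
X=X_1+\psi X_2+O(t),\qquad K=K_1+\psi K_2+O(t),\\
Y=2X_1+\lambda_2\psi X_2+\dot\psi j_2/k+O(t).
\end{gather*}
For small $t$ we have $\dot\psi j_2\ge0$, and $X_1$ has a positive lower bound in this interval. Hence we can fix $t$ so that \eqref{XY} holds for $k\le k_2+1$ and $j(k_2)<0<K(k_2)$.

\emph{Step 3.} For any smooth function $\lambda>-2$, system \eqref{jK} with $Y=\lambda X$ is a regular linear system for $(j,K)$, since it gives
\[
X=\frac M{1+\lambda k^2+k^4},\qquad M:=\ell(j+k^2K)-2k .
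\]
The functions from Step~2 solve it with $\lambda:=Y/X>\lambda_*$. We interpolate smoothly between this $\lambda$ and the constant $2$ in an interval $[k_2,k_3]$, put $\lambda=2$ for $k\ge k_3$, and solve the modified system for $k\ge k_2$. If $k_3-k_2$ is small, then $j<0<K$ and $M>0$ in $[k_2,k_3]$. For $k\ge k_3$,
\[
\dot K=kX,\qquad \dot M=2(\ell-1)+\ell(2-\ell)kK+2\ell(k+k^3)X .
\]
As $\ell\in\{1,2\}$, the functions $K$, $M$ and $X$ remain positive. The derivative of $k^{-\ell}j$ is $-k^{-\ell-1}X<0$, so $k^{-\ell}j$ stays below a negative constant.

\emph{Step 4.} We now have a solution of \eqref{linear} with compactly supported $\nu$ which satisfies (1) and (2). For any solution with $\nu=0$ near $\theta=0$, there is $\delta\in\R$ such that, near $0$,
\begin{equation}\label{nearzero}
wy=\delta+\int_0^\theta w,\qquad (S^nv)'=2S^ny'=O(\theta).
\end{equation}
So $S^nv=-C^\ell k^{-\ell}j$ has a limit as $\theta\to0$. It is positive for the solution of Step~3 and negative for $(y_1,v_1,0)$. Let $(y_*,v_*,\nu)$ be the convex combination of these two solutions for which the limit is zero. It satisfies (1) and (2).

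If $\delta=0$, then \eqref{nearzero} gives $v_*=O(\theta)$ and $G_*=-\frac{2\theta}{n-1}+O(\theta^3)$, which contradicts (1). Thus $\delta\ne0$, and \eqref{nearzero} gives $v_*=O(\theta^{-\ell})$ and $wG_*\to2\ell\delta$. By (1) we conclude that $\delta>0$.
\end{proof}

We fix these functions and a primitive $\mu$ of $\nu+\frac\kappa3G_*$. Then
\begin{equation}\label{mu}
\mu'+G_*>0\ \text{ in }(0,\pi),\qquad 0\le\mu'\lesssim\theta^{-1}\ \text{ near }0 .
\end{equation}
From now on implicit constants may depend on these choices.

\section{Approximation}\label{sect:approx}

In this section we construct exact solutions of \eqref{radial} which approximate the solution of Lemma~\ref{lem:linear}. The two poles are treated separately.

\subsection{The south pole}

\begin{lemma}\label{lem:south}
Let $u=u_0+tu_1$ with $t>0$ small and $\theta\in[\frac{2\pi}3,\pi]$.
\begin{enumerate}
\item For every smooth $f$, the equation $\cM m=f$ has a smooth solution.
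\item The equation $\cM m=t$ has a smooth solution $m_t=1+O(t)$ which satisfies \eqref{strict}.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z:=1+\cos\theta\in[0,\frac12]$. We have $s=-\beta SC$ and $y'+\ell ky=t$. If $n=3$, then $\chi$ vanishes both for $t=0$ and for $z=0$. By \eqref{yeq},
\[
\cM m=-z\Gamma_1\partial_zm+t\Gamma_2m,
\]
where $\Gamma_1>0$ and $\Gamma_2$ are smooth in $(z,t)$ up to $t=0$, with $\Gamma_1=2\beta$ and $\Gamma_2=1$ at $z=0$. Set
\[
\gamma:=\frac t{2\beta}\in(0,1),\qquad J:=\exp\int_0^z\Big(\frac{t\Gamma_2}{\Gamma_1}-\gamma\Big)\frac{dz}z,\qquad \tilde f:=\frac f{\Gamma_1J}.
\]
The equation reads $(\gamma-z\partial_z)(m/J)=\tilde f$, and it has the smooth solution
\[
m=J\Big(\frac{\tilde f(0)}\gamma-\int_0^1\tau^{-\gamma-1}\big(\tilde f(\tau z)-\tilde f(0)\big)\,d\tau\Big).
\]
For $f=t$ we have $\tilde f(0)=\gamma$. So $m_t$ is smooth in $(z,t)$ and equals $1$ for $t=0$. By Lemma~\ref{lem:expansion} and \eqref{yeq}, the $t$-derivatives of $N'/N$ and $m_t'/m_t$ at $t=0$ are $G_1$ and $\frac\kappa3G_1$. Taylor's formula for $\partial_z\log N$ and $\partial_z\log m_t$ gives
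\[
\frac{N'}{SN}=t\frac{G_1}S+O(t^2),\qquad \frac{m_t'}{Sm_t}=\frac{\kappa t}3\frac{G_1}S+O(t^2)
\]
uniformly up to the pole. Now \eqref{strict} follows from \eqref{G1}.
\end{proof}

\subsection{The north pole}
Near $\theta=0$ we use the smooth flow $u_c$ with $a=1$ and $b=-\frac nw\int_0^\theta w$. It satisfies $s=0$ and
\begin{equation}\label{core}
y=\beta\theta+O(\theta^3),\qquad q=\frac n{n+1}\theta^2+O(\theta^4),\qquad v=\frac{2\beta}{n+1}\theta+O(\theta^3).
\end{equation}
As $\Sigma_{r\theta}=0$, equation \eqref{radial} is solved by $m_c:=c/((n-1)H_a(1,q,0))$. The function $H(1,q,0)$ is analytic and even in $q$; for $n=3$, changing the sign of $q$ swaps two eigenvalues. Using $H_a=2H-qH_q$ at $(1,q,0)$, we obtain
\[
H(1,q,0)=\frac\beta2+\frac{\ell-\kappa}{2(n-1)}q^2+O(q^4),\qquad H_a(1,q,0)=\beta+O(q^4).
\]
Thus $N$ and $m_cN$ are analytic functions of $q^2$ with positive derivatives at $0$. Consequently $(N,m_c)$ is monotone near the north pole, including the pole itself, and
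\begin{equation}\label{coremon}
N'\approx\theta^3,\qquad |m_c'/m_c|\lesssim\theta^7 .
\end{equation}

We use this solution in the cone $\theta\le h$, where $h$ is small, and choose
\[
c=\eta:=\frac n\delta\int_0^hw\approx h^{\ell+1}.
\]
Then $wy=\eta\delta$ at $\theta=h$. So the cone reproduces the singularity in Lemma~\ref{lem:linear}(3) with amplitude $\eta$, and $\eta>0$ because $\delta>0$.

\begin{proposition}\label{prop:north}
Fix $\theta_2\in(\frac\pi2,\pi)$. For all small $h$ there exist a smooth flow $u$ and a smooth $m>0$ on $[0,\theta_2]$ with $\cM m=\eta$ such that
\begin{enumerate}
\item $(u,m)=(u_c,m_c)$ in $[0,h]$ and $m=\exp(\eta\mu)$ in $[2h,\theta_2]$;
\item $e\to e_0$ and $\eta^{-1}(y,v)\to(y_*,v_*)$ in $C^\infty_\loc((0,\theta_2])$ as $h\to0$;
\item \eqref{mon} holds in $(0,\theta_2]$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first allow the viscosity to jump at $h$. For $\theta\ge h$ let $m:=\exp(\eta\mu)$, and solve \eqref{system} with $c=\eta$ and the values $a=1$, $b$ and $T=0$ of $u_c$ at $h$. By \eqref{mu}, $m\to1$ uniformly in $[h,\theta_2]$ as $h\to0$.

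\emph{Step 1: estimates near the cone.} Put $U:=wy/\eta$ and $V:=wv/\eta$. By \eqref{core}, $U(h)=\delta$ and $|V(h)|\le\delta$. By \eqref{kinematic},
\begin{equation}\label{UV}
(S^2V)'=2S^2U'-2\ell SCU .
\end{equation}
Let $\theta_0$ be small; the constants below do not depend on $h$ or $\theta_0$. Consider a subinterval of $[h,\theta_0]$ starting at $h$ in which $|U|\le2\delta$ and $|V|\le10\delta$. There $|y|+|v|\lesssim\eta\theta^{-\ell}\lesssim h$, and so $|e-e_0|\lesssim h\theta$. By \eqref{inverse},
\begin{equation}\label{sizes}
a=1+O(\theta^2),\quad q=O(\theta^2),\quad s=O(\theta),\quad kb=-\beta+O(\theta^2),\quad b'=-\beta+O(\theta^2).
\end{equation}
If $n=3$, then $\eta\approx h^2$, and \eqref{chi} gives
\begin{equation}\label{chisize}
|\chi|\lesssim\eta,\qquad|\chi'|\lesssim\theta|y'|+\eta/\theta .
\end{equation}
Since $|s'|+|g_1'|\lesssim1+|y'|$, it follows that $|Z|\lesssim\theta^2|y'|+\eta$. In both dimensions, \eqref{yeq} and \eqref{mu} now yield $|y'+\ell ky|\lesssim\theta^2|y'|+\eta$. After absorbing, we get $|y'+\ell ky|\lesssim\theta|y|+\eta$. Therefore
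\begin{equation}\label{Uest}
|U'|\lesssim\theta,\qquad|U-\delta|\lesssim\theta^2,\qquad|V|\le5\delta+O(\theta^2),
\end{equation}
where the last bound comes from \eqref{UV}. For small $\theta_0$ this improves the assumed bounds. Hence the solution exists and satisfies \eqref{sizes}--\eqref{Uest} in all of $[h,\theta_0]$.

\emph{Step 2: monotonicity near the cone.} We decrease $\theta_0$ if necessary. By \eqref{Uest},
\[
-y'=\frac\eta w(\ell kU-U')\approx\eta\theta^{-\ell-1}\lesssim1 .
\]
Hence $s'=b'+y'\le-1$, and since $s(h)=0$ we obtain $sy'\gtrsim(\theta-h)\eta\theta^{-\ell-1}$. By \eqref{sizes} and \eqref{chisize}, the other terms on the right-hand side of \eqref{Nprime} are $O(\eta\theta^{2-\ell})$. So $N'>0$ unless $\theta-h\lesssim\theta^3$, which for small $\theta_0$ means that $\theta-h\lesssim h^3$.

In this remaining range, $s=O(h^3)$, $q=q(h)+O(h^4)$ and $v=v(h)+O(h^3)$. Thus $qv\approx h^3$ by \eqref{core}. If $n=3$, then also $\chi=-\frac32q+O(h^4)$, $\chi'=-3v+O(h^3)$ and $g=\frac29+O(h^2)$, so that $\frac12(g\chi^2)'=qv+O(h^4)$. As $sy'\ge0$, we conclude that
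\[
NN'\ge(\ell-\kappa)qv-O(h^4)>0 .
\]
Since $m'\ge0$ near $0$, we have \eqref{mon} in $[h,\theta_0]$, with one-sided derivatives at $h$. The number $\theta_0$ is now fixed.

\emph{Step 3: convergence.} By \eqref{UV} and \eqref{Uest}, every sequence $h\to0$ has a subsequence along which $\eta^{-1}(y,v)$ converges locally uniformly in $(0,\theta_0]$. By Lemma~\ref{lem:expansion}, the limit $(\bar y,\bar v)$ solves
\[
\bar y'+\ell k\bar y-\beta SC\big(\mu'-\tfrac\kappa3G[\bar y,\bar v]\big)=1,\qquad\bar v'=2\bar y'-nk\bar v .
\]
This system is regular in $(0,\pi)$, as the coefficient of $\bar y'$ is $1-\kappa S^2C^2$. Moreover, $w\bar y\to\delta$ and $w\bar v$ is bounded as $\theta\to0$.

The pair $(y_*,v_*)$ has the same properties. The differences $\bar U:=w(\bar y-y_*)$ and $\bar V:=w(\bar v-v_*)$ satisfy \eqref{UV}, $\bar U(0^+)=0$ and $|\bar U'|\lesssim\theta(|\bar U|+|\bar V|)$. Integrating, we find that
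\[
\sup_{(0,\theta)}(|\bar U|+|\bar V|)\lesssim\theta^2\sup_{(0,\theta)}(|\bar U|+|\bar V|).
\]
Thus $(\bar y,\bar v)=(y_*,v_*)$ near $0$, and hence in $(0,\theta_0]$.

By Lemma~\ref{lem:expansion}, the system for $(e,y/\eta,v/\eta)$ depends smoothly on $\eta$ up to $\eta=0$ on compact subintervals of $(0,\pi)$. By continuous dependence, the solution exists up to $\theta_2$ for small $h$ and satisfies (2). In $[\theta_0,\theta_2]$ we then have $N'/N=\eta(G_*+o(1))$ and $m'/m=\eta\mu'$. So \eqref{mon} holds there by Lemma~\ref{lem:linear}(1) and \eqref{mu}.

\emph{Step 4: removing the jump.} Fix a small $h$. For $0<t<h$, let $\psi$ be a smooth non-decreasing function which is $0$ near $h$, equals $1$ in $[h+t,\theta_2]$ and satisfies $\psi'\le2/t$. Redefine
\[
\log m:=(1-\psi)\log m_c+\psi\eta\mu,
\]
and solve \eqref{system} with the same initial values. This continues $(u_c,m_c)$ smoothly.

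In the following estimates $t\to0$, and the constants in $O(\cdot)$ may depend on $h$. The system \eqref{system} does not contain $m'$. Hence $(a,b,T)'=O(1)$ and $T=O(t)$ in $[h,h+t]$. From $H_s=2T/m$ and $m'=O(1/t)$ we obtain $s=O(t)$ and $s'=O(1)$. Therefore, in $[h,h+t]$,
\[
NN'=2sH_a+\big(2s+(n-1)v\big)H_q+s'H_s=(n-1)v(h)H_q(1,q(h),0)+O(t).
\]
The main term is the value of $NN'$ for $u_c$ at $h$, which is comparable to $h^3$. Since $m_c<\exp(\eta\mu)$ and $\mu'\ge0$, we also have $m'/m\ge-|m_c'/m_c|$. By \eqref{coremon}, condition \eqref{mon} holds in $[h,h+t]$ for small $t$.

In $[h+t,\theta_2]$ the new and the old solution solve the same smooth system, and their data differ by $O(t)$. Choosing $t=t(h)$ small enough, we retain both \eqref{mon} and (2).
\end{proof}

\section{Irregularity of weak solutions and minimizers}\label{sect:proofs}

\subsection{Weak solutions}

\begin{proof}[Proof of Theorem~\ref{thm:PDE}]
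Let first $n\in\{3,4\}$. Fix $I=[\theta_1,\theta_2]\subset(\frac{2\pi}3,\pi)$, and let $(u^+,m^+)$ be the solution from Proposition~\ref{prop:north}. For $\tau$ close to $1$, we set
\[
u^-:=A(u_0+\tau\eta u_1),\qquad m^-:=\frac{m_{\tau\eta}}{A\tau},
\]
with $m_{\tau\eta}$ from Lemma~\ref{lem:south}. The constant $A$ is chosen so that $e^-(\theta_1)=e^+(\theta_1)$; thus $A\to1$ as $h\to0$. Since $D_\xi H$ is $1$-homogeneous, $(u^-,m^-)$ solves \eqref{radial} with $c=\eta$. It satisfies \eqref{strict} in $[\theta_1,\pi]$.

In what follows, $\varsigma$ denotes any quantity of size $O(|\tau-1|)+o(1)$, where $o(1)\to0$ as $h\to0$, uniformly in $\tau$. By Proposition~\ref{prop:north}(2), Lemma~\ref{lem:linear}(2), the equation $e'=v$ and \eqref{inverse}, we have $\|b^--b^+\|_{C^3(I)}=\eta\varsigma$. Let $\psi$ be a fixed smooth function which is $0$ near $\theta_1$ and $1$ near $\theta_2$. Let $u$ be the flow in $I$ with $b=b^++\psi(b^--b^+)$. Then $e=e_0+o(1)$ and
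\[
\|\eta^{-1}(y,v)-(y_1,v_1)\|_{C^1(I)}=\varsigma .
\]
Define $m$ in $I$ by $\cM m=\eta$ and $m(\theta_1)=m^+(\theta_1)$. This is the linear equation $\Sigma_{r\theta}m'+(\cM1)m=\eta$, in which $|\Sigma_{r\theta}|\approx1$ and $\cM1=O(\eta)$. Hence $m=1+O(\eta)$ and $m'=O(\eta)$. Lemma~\ref{lem:expansion} and \eqref{yeq} then give
\[
N'/N=\eta(G_1+\varsigma),\qquad m'/m=\eta(\tfrac\kappa3G_1+\varsigma).
\]
So there is $\tau_0>0$ such that \eqref{mon} holds in $I$ whenever $|\tau-1|\le\tau_0$ and $h$ is small.

The difference $m(\theta_2)-m^-(\theta_2)=1-\frac1\tau+o(1)$ is continuous in $\tau$. We fix a small $h$ and then $\tau\in[1-\tau_0,1+\tau_0]$ for which it vanishes. Near $\theta_1$ and $\theta_2$, the function $m$ solves the same initial value problem as $m^+$ and $m^-$, respectively. Thus the three pieces form a smooth flow $u$ and a smooth viscosity $m$ on the whole sphere. They satisfy \eqref{radial} with $c=\eta>0$, and $(N,m)$ is monotone.

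By Proposition~\ref{prop:phi}, $u$ and $P=c\log r+P_0$ solve \eqref{stokes} for some $\phi$ satisfying Assumption~\ref{ass:phi}. The field $u$ is $1$-homogeneous and smooth away from the origin, hence Lipschitz. The function $\|Eu\|=N$ is $0$-homogeneous and not constant, so it is discontinuous at the origin.

If $n>4$, write $x=(x',x'')\in\R^4\times\R^{n-4}$ and use the velocity $(u(x'),0)$ and the pressure $P(x')$, with the same $\phi$.
\end{proof}

\subsection{Minimizers}
We perturb the solution $(u,m,c,P_0)$ just constructed, keeping $c$ fixed. Let $X^i$ be the space of axisymmetric functions in the Sobolev space $W^{i,2}$ of the sphere, and let $X^i_0$ be the subspace of functions with mean zero. We write $\nabla$ and $\Delta$ for the gradient and the Laplacian on the sphere. By \eqref{divfree}, a flow on the whole sphere is determined by a function $a$ with mean zero through $be_\theta=-n\nabla\Delta^{-1}a$. Let $\mathcal L:X^{12}_0\to X^{10}$ be the derivative of $a\mapsto\cM m$ at our solution. Hats denote first variations.

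\begin{lemma}\label{lem:onto}
There is a finite-dimensional space $\mathcal V$ of smooth functions of $\theta$ such that
\begin{enumerate}
\item $\mathcal LX^{12}_0+\cM\mathcal V=X^{10}$;
\item there exist smooth $\hat a\in X_0^{12}$ and $\hat m\in\mathcal V$ with $\mathcal L\hat a+\cM\hat m=0$ such that $(\hat N/N)'/S>0$ and $(\hat m/m)'/S\ge0$ at $\theta=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The components of $Eu$ other than $s$ depend on $a$ through operators of order zero. Since $D^2_\xi H>0$, the operator $\mathcal L$ is the sum of a second order elliptic operator on the sphere and a compact operator. So its range is closed and has finite codimension. For (1), it therefore suffices to write every smooth $f$ as $\mathcal L\hat a+\cM\hat m$ with smooth $\hat a$ and $\hat m$.

By Lemma~\ref{lem:south}(1) and a cut-off, we may assume that $f=0$ near $\pi$. The equation $\mathcal L\hat a=f$ is a linear ordinary differential equation of third order for $\hat b$, regular in $(0,\pi)$. Take the solution which vanishes near $\pi$. Multiply it by a cut-off function which is $0$ near $0$ and $1$ in $[\frac h2,\pi]$, and define $\hat a$ by \eqref{divfree}. Then $f-\mathcal L\hat a$ is smooth and supported in $[0,\frac h2]$. In $[0,h]$ the operator $\cM$ is multiplication by $n\Sigma_{rr}>0$. This gives $\hat m$ and proves (1).

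For (2), let $\hat u$ be a smooth flow supported in $[0,\frac h2]$ which equals $-u_0$ near $\theta=0$. Define $\hat m$ by division as before, and add it to $\mathcal V$. Near $\theta=0$, the variation of $H(Eu)$ is
\[
-\Sigma:Eu_0=-\beta(C^2\Sigma_{rr}+S^2\Sigma_{\theta\theta})=-\beta+\beta^2\theta^2+O(\theta^4).
\]
Since $N^2=\beta+O(\theta^4)$, this gives the claim on $\hat N$. Furthermore, $s=\hat y=\hat v=0$ and $\hat s=\beta SC$ near $0$. If $n=4$, then \eqref{yeq} gives $\hat m=0$ there. If $n=3$, then $\hat s\chi g_1=-\frac38\theta^3+O(\theta^5)$, while $\chi$, $g_2$ and their variations are $O(\theta^2)$. Hence $\hat Z=-\frac32\theta^2+O(\theta^4)$. As $c/m=3+O(\theta^8)$, equation \eqref{yeq} gives $\hat m/m=\frac\kappa2\theta^2+O(\theta^4)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:functional}]
Let $\epsilon$ be close to $0$, and let $\zeta=(\tilde a,\tilde m,\tilde P_0)\in X^{12}_0\times(m+\mathcal V)\times X^{11}_0$ be close to $\zeta_0:=(a,m,P_0)$, where $P_0$ is normalized to have mean zero. Define
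\[
\tilde u:=r\big(\tilde ae_r-\nabla\Delta^{-1}(n\tilde a+\epsilon\tilde P_0)\big)-\frac{\epsilon c}n\Big(\log r-\frac1n\Big)x .
\]
Then $\div\tilde u=-\epsilon(c\log r+\tilde P_0)$. The logarithm enters $E\tilde u$ only through a multiple of the identity, so $E^D\tilde u$ is $0$-homogeneous. Let $\sigma:=\tilde mD_\xi H(E^D\tilde u)$, and let $\Pi\in X^{11}_0$ be the function whose gradient is the tangential part of $r\div\sigma$. Since $W^{11,2}$ is an algebra on the sphere and $E^D\tilde u\neq0$, the map
\[
\mathcal F(\epsilon,\zeta):=(x\cdot\div\sigma-c,\ \tilde P_0-\Pi)\in X^{10}\times X^{11}_0
\]
is smooth, and $\mathcal F(0,\zeta_0)=0$. For $\epsilon=0$, $\sigma$ does not depend on $\tilde P_0$. Hence $D_\zeta\mathcal F(0,\zeta_0)$ is surjective by Lemma~\ref{lem:onto}(1). Its kernel contains a vector whose first two components are those of Lemma~\ref{lem:onto}(2).

By the implicit function theorem, there is a smooth curve $\zeta_t$ with this tangent vector at $t=0$ and $\mathcal F(0,\zeta_t)=0$. Let $\tilde N:=\|E^D\tilde u\|$. The functions
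\begin{equation}\label{two}
(\log\tilde N)'/S\quad\text{and}\quad(\log(\tilde m\tilde N))'/S
\end{equation}
depend smoothly on $(\epsilon,\zeta)$ as elements of $C([0,\pi])$. At $(0,\zeta_0)$ they are positive in $(0,\pi]$ and vanish at $\theta=0$, where their derivatives along the curve are positive. So they are positive in $[0,\pi]$ at $(0,\zeta_t)$ for a small $t>0$. At this point $D_\zeta\mathcal F$ is still surjective. A second application of the implicit function theorem gives $\epsilon>0$ and $\zeta$ such that $\mathcal F(\epsilon,\zeta)=0$ and both functions in \eqref{two} are positive in $[0,\pi]$.

The equation $\mathcal F(\epsilon,\zeta)=0$ says that $\div\sigma=D(c\log r+\tilde P_0)$, that is,
\[
\div\big(\epsilon\tilde mD_\xi H(E^D\tilde u)+(\div\tilde u)I_n\big)=0\quad\text{in }\R^n\setminus\{0\}.
\]
This system has smooth coefficients and satisfies the strict Legendre--Hadamard condition, and $\tilde u$ is of class $C^3$ away from the origin. By Schauder estimates it is smooth there. So $(\tilde N,\epsilon\tilde m)$ is a smooth pair satisfying \eqref{strict} in $[0,\pi]$, and it is therefore monotone.

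By Proposition~\ref{prop:phi} with $p=2$, the field $\tilde u\in W^{1,2}_\loc$ solves the Euler--Lagrange system of \eqref{hencky} in $\R^n$. By convexity it is a local minimizer. Finally, $D\tilde u=-\frac{\epsilon c}n(\log r)I_n+O(1)$.
\end{proof}

\section{Examples}\label{sect:examples}

We close with three settings in which the theorems give singular solutions. In the first two, $n\in\{3,4\}$ and $u$, $P$, $\phi$ are from Theorem~\ref{thm:PDE}.

\begin{example}[Convective term]
The field $f:=(u\cdot D)u$ is $1$-homogeneous and smooth away from the origin, hence Lipschitz. Thus the steady generalized Navier--Stokes system
\[
(u\cdot D)u-\div D_\xi F(Eu)+DP=f,\qquad\div u=0,
\]
with a Lipschitz force has a solution which is not $C^1$.
\end{example}

\begin{example}[Variable exponent growth]
Let $p(\cdot)\ge p$ be a bounded smooth exponent. Let $\vartheta$ be a smooth non-decreasing function on $(0,\infty)$ which vanishes on the range of $\|Eu\|$ and equals $\log t$ outside a compact set. Define
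\[
\tilde\phi(x,t):=\int_0^t\phi'(\tau)\exp\big((p(x)-p)\vartheta(\tau)\big)\,d\tau .
\]
Then $\partial_t^2\tilde\phi(x,t)\approx t^{p(x)-2}$, and $(u,P)$ solves the Stokes system with the potential $\tilde\phi(x,\|\xi\|)$. So no smoothness of the exponent yields an analogue of the $C^{1,\alpha}$-theorem of \cite{HO22b} for Stokes systems with $p(x)$-growth, even in dimension three.
\end{example}

\begin{example}[Uniformly convex functionals on $\R^{3\times3}$]
Let $n=3$, and let $F$ and $u$ be from Theorem~\ref{thm:functional}. Note that $|E^Du|$ is bounded away from zero. For small $t>0$, set $F_0(\xi):=t(1+|\xi|^2)$ and $F_1:=F_0+\vartheta(F-F_0)$. Here $\vartheta$ is smooth and convex, with $\vartheta(\tau)=\max\{\tau,0\}$ for $|\tau|\ge\frac t2$. Then $F_1$ is smooth on $\Sym$, $D^2_\xi F_1\approx1$, and $F_1=F$ near the range of $E^Du$. For $\xi\in\R^{3\times3}$ with trace-free symmetric part $\xi^D$, define
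\[
W(\xi):=F_1(\xi^D)+\tfrac12(\operatorname{tr}\xi)^2+\gamma\big((\operatorname{tr}\xi)^2-\operatorname{tr}(\xi^2)\big).
\]
The last term is a null Lagrangian, and $-\operatorname{tr}(\xi^2)=|\xi^{\mathrm{skew}}|^2-|\xi^{\mathrm{sym}}|^2$. Hence, for small $\gamma>0$, the function $W$ is smooth with $D^2_\xi W\approx1$, and $u:\R^3\to\R^3$ is a non-Lipschitz local minimizer of $\int W(Du)\,dx$. As far as we know, the smallest target dimension previously obtained for such a minimizer on $\R^3$ was five \cite{SY00,SY02}.
\end{example}

\end{document}
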